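\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{Lem}{Lemma}[section]
\newtheorem{The}{Theorem}[section]
\newtheorem{Pro}{Proposition}[section]
\newtheorem{Rem}{Remark}[section]

\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\tP}{\widetilde{\mathbb P}}
\newcommand{\tE}{\widetilde{\mathbb E}}
\newcommand{\cL}{\mathcal L}
\newcommand{\cS}{\mathcal S}
\newcommand{\cE}{\mathcal E}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cI}{\mathcal I}
\newcommand{\eps}{\varepsilon}
\newcommand{\pa}{\partial}
\newcommand{\be}{\overline{\eta}}

\title{Power law decay towards equilibrium for stochastic
reaction-diffusion systems with arbitrary initial densities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study random walkers on a $d$-dimensional lattice which take part in reversible
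reactions such as $\mathcal A+\mathcal B\rightleftharpoons\mathcal C$.
Zel'dovich and Ovchinnikov predicted in 1977 that the mean concentrations of such a system
relax algebraically, although the rate equations relax exponentially.

We prove this prediction for $d\le3$ and arbitrary positive diffusion coefficients, and in
every dimension for equal diffusion coefficients. The rates need not be small and the data
need not be close to equilibrium. Firstly, for closed complex balanced networks without
boundary equilibria and i.i.d.\ initial data, we determine the correction of order $t^{-d/2}$
to the expectation of every local observable. Secondly, for one reversible reaction we deduce
the exact amplitude of the concentrations, which confirms the formulas of Rey and Cardy.
\end{abstract}

\section{Introduction}

This paper is concerned with the large time behaviour of the reaction-diffusion master
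equation. Particles of species $i=1,\dots,I$ live on the torus
$\mathbb T=(\mathbb Z/N\mathbb Z)^d$, and $\eta_i(x)$ is the number of particles of species $i$
at $x$. We are given diffusion coefficients $D_i>0$ and finitely many reactions
$\alpha\to\beta$, with $\alpha,\beta\in\mathbb N^I$ and rate constants $k_{\alpha\beta}>0$.
The Markov process $\eta_t$ has the generator
\begin{align}
\cL G(\eta)={}&\sum_{i,x}\sum_{y\sim x}D_i\,\eta_i(x)
\bigl(G(\eta-\mathbf 1_{i,x}+\mathbf 1_{i,y})-G(\eta)\bigr)\nonumber\\
&+\sum_x\sum_{\alpha\to\beta}k_{\alpha\beta}\,(\eta(x))_\alpha
\bigl(G(\eta-\alpha_x+\beta_x)-G(\eta)\bigr).\label{gen}
\end{align}
Here $(n)_\alpha=\prod_in_i(n_i-1)\cdots(n_i-\alpha_i+1)$, while $\mathbf 1_{i,x}$ is one
particle of species $i$ at $x$ and $\alpha_x$ is the complex $\alpha$ placed at $x$.
The initial vectors $\eta_0(x)$ are i.i.d., with a law which does not depend on $N$ and has
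finite moments of all orders. We write $\mu_t$ for the law of $\eta_t$,
$u(t)=\EE\,\eta_t(0)$ for the mean concentrations, and $u^0=u(0)$.

The conservation laws form the space
\[
\cS=\{\phi\in\R^I:\ \phi\cdot\alpha=\phi\cdot\beta\ \text{ for all reactions }\alpha\to\beta\}.
\]
We assume that the system is closed, complex balanced \cite{HJ} and free of boundary
equilibria:
\begin{itemize}
\item[(H1)] $\cS$ contains a vector with positive entries.
\item[(H2)] There is $c\in(0,\infty)^I$ with $\phi\cdot c=\phi\cdot u^0$ for all $\phi\in\cS$,
and $\sum_\beta k_{\alpha\beta}c^\alpha=\sum_\beta k_{\beta\alpha}c^\beta$ for every complex
$\alpha$.
\item[(H3)] If $u\in[0,\infty)^I$ satisfies $\phi\cdot u=\phi\cdot c$ for all $\phi\in\cS$, and
$(u/c)^\alpha=(u/c)^\beta$ for all reactions, then $u=c$.
\end{itemize}
Operations on vectors are componentwise. The equilibrium is the product $\nu$ of Poisson laws
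with means $c_i$, see \cite{ACK}.

We choose a basis $e_1,\dots,e_m$ of $\cS$ and numbers $\lambda_a>0$ such that
\begin{equation}\label{basis}
\sum_ic_i\,e_{a,i}e_{b,i}=\delta_{ab},\qquad
\sum_iD_ic_i\,e_{a,i}e_{b,i}=\lambda_a\delta_{ab}.
\end{equation}
The $\lambda_a$ are the diffusion coefficients of the conserved modes. For small $y\in\R^m$,
let $c(y)$ be the vector of the form $c\exp(\phi)$, $\phi\in\cS$, with
$e_a\cdot(c(y)-c)=y_a$. It exists by the inverse function theorem, and $\pa_ac(0)=c\,e_a$.
It is again complex balanced, so the Poisson product measure $\nu_y$ with means $c(y)$ is
invariant. Hence every symmetric matrix $\Theta$ defines an invariant signed measure
\[
q_\Theta=\frac12\sum_{a,b}\Theta_{ab}\,\pa_a\pa_b\nu_y\Big|_{y=0}.
\]
Finally, we set
\begin{equation}\label{Theta}
\Gamma_{ab}=\operatorname{Cov}\bigl(e_a\cdot\eta_0(0),e_b\cdot\eta_0(0)\bigr)-\delta_{ab},
\qquad
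\Theta_{ab}(t)=\frac{\Gamma_{ab}}{(4\pi(\lambda_a+\lambda_b)t)^{d/2}}.
\end{equation}
Thus $\Gamma$ is the difference between the initial and the equilibrium covariance of the
conserved quantities. Our first main result states that this difference governs the
relaxation of every local observable.

\begin{The}\label{main}
Assume (H1)--(H3), and let $d\le3$ or $D_1=\dots=D_I$. There is $\kappa=\kappa(d)>0$ with the
following property. If $g$ depends on finitely many sites and grows at most polynomially,
then there is a constant $C$ such that
\[
\bigl|\EE\,g(\eta_t)-\nu[g]-q_{\Theta(t)}[g]\bigr|\le C\,t^{-d/2-\kappa}
\qquad\text{for all }t\ge C,\ N\ge t^2 .
\]
\end{The}

\begin{Rem}
The constant does not depend on $N$, so the estimate holds for every limit point of $\mu_t$ as
$N\to\infty$. We have not optimised $\kappa$. Unequal diffusion coefficients in $d\ge4$ are not
covered. This restriction enters only in Step 3 of the proof of Proposition \ref{decay}.
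\end{Rem}

The process has no closed moment equations and in general no monotonicity, and the relative
entropy of $\mu_0$ is proportional to the volume. The proof has two parts.

In the first part we show that the entropy in a box of side about $\sqrt t$ is at most
$t^{\eps}$ at time $t$, even after conditioning on any event of polynomially small probability.
Entropy balances in boxes go back to Holley and Stroock \cite{HS} and Fritz \cite{Fr}. To bound
the entropy by its dissipation, we reduce to an inequality for spatial averages. This is a
stochastic version of the argument of Desvillettes and Fellner \cite{DF}. As in the work of
Fellner and Laamri \cite{FL}, reactions of arbitrary order are handled by using the reaction
term only on a bounded set of states.

Such entropy bounds control observables only to the order $t^{-d/4}$. In the second part we use
that $\mu_t-\nu-q_\Theta$ solves a linear equation, and we improve its total variation norm from
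one box to a smaller one, adjusting $\Theta$ each time. The iteration is modelled on large-scale
regularity in homogenisation \cite{AL,AKM}, with the measures $q_\Theta$ in the role of harmonic
polynomials. It also uses a version of the cutoff estimate of \cite{JLQY}.
\medskip

The second main result is the law predicted by Zel'dovich and Ovchinnikov \cite{ZO}.

\begin{The}\label{single}
Consider one reversible reaction $\alpha\rightleftharpoons\beta$, where $\alpha,\beta\ne0$ have
disjoint supports, and put $\gamma=\beta-\alpha$. Let the initial occupation numbers be
independent Poisson variables with means $u^0_i\ge0$, and assume that $u^0+\R\gamma$ meets
$(0,\infty)^I$. Then (H1)--(H3) hold. If $d\le3$ or $D_1=\dots=D_I$, then, uniformly in
$N\ge t^2$,
\[
u(t)-c=\mathsf A\,t^{-d/2}\,(u^0-c)+O(t^{-d/2-\kappa}),
\]
where
\[
\mathsf A=\frac1{2\sum_i\gamma_i^2/c_i}\sum_{a,b}
\frac{\bigl(\sum_i\gamma_ie_{a,i}e_{b,i}\bigr)^2}{(4\pi(\lambda_a+\lambda_b))^{d/2}}.
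\]
Moreover $\mathsf A>0$, unless the reaction has the form
$n\mathcal A\rightleftharpoons n\mathcal B$.
\end{The}

\begin{Rem}
Let all diffusion coefficients equal $D$, and let $K$ be the ratio of the forward and the
backward rate constant. For $2\mathcal A\rightleftharpoons\mathcal C$ and
$\mathcal A+\mathcal B\rightleftharpoons\mathcal C$, the number $(8\pi D)^{d/2}\mathsf A$
equals, respectively,
\[
\frac{2K}{(1+4Kc_1)^3}\qquad\text{and}\qquad
\frac{K\,(1+K(c_1+c_2+2c_3))}{(1+K(c_1+c_2))^3}.
\]
These are formulas (2) and (3) of Rey and Cardy \cite{RC}. The Theorem includes the usual
experiment, in which no $\mathcal C$ is present initially.
\end{Rem}

Section \ref{known} reviews earlier work and collects elementary bounds. Section
\ref{entropy} contains the entropy estimates. In Section \ref{conv} we carry out the iteration
over scales and prove Theorems \ref{main} and \ref{single}.

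\section{Known results and a priori bounds}\label{known}

The closest earlier results are the following.
\begin{enumerate}
\item Formal derivations. After \cite{ZO}, the power law was obtained in general dimension by
Kang and Redner \cite{KR}. Rey and Cardy \cite{RC} computed the amplitude for the model
\eqref{gen} from a formal expansion of Langevin equations with complex noise; see also Gopich,
Ovchinnikov and Szabo \cite{GOS}. The same mechanism for general observables after a quench is
discussed in \cite{LMMR}.
\item Reversible binding. For a single binding site among diffusing ligands, Gopich and Agmon
\cite{GA,AG} derived the asymptotics by an iteration in Laplace--Fourier space.
\item Irreversible reactions. Bramson and Lebowitz \cite{BL} proved the decay rates for
$\mathcal A+\mathcal B\to\emptyset$ with equal diffusion coefficients.
\item Conservative dynamics. The decay $t^{-d/2}$ of the variance of the semigroup under the
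equilibrium measure is known, with its constant, for zero-range processes \cite{JLQY} and
non-gradient exclusion processes \cite{GY}. Non-equilibrium initial laws were treated for the
symmetric exclusion process, which is self-dual, in \cite{FGL}.
\end{enumerate}
We know of no earlier proof of the law for \eqref{gen} with nonlinear reactions and data far
from equilibrium.
\medskip

\noindent\textbf{Notations:} Let $T$ be a large parameter and $N\ge T^2$. A quantity is
\emph{negligible} if it is $O(T^{-A})$ for every $A$. An event holds \emph{with overwhelming
probability} (w.o.p.) if its complement has negligible probability. We write $X\prec Y$ if, for
every $\eps>0$, we have $|X|\le T^\eps Y$ for large $T$ (w.o.p.\ if $X$ is random). All such
statements are uniform in $N$ and in the times, boxes and test functions involved.

Let $\Lambda_r=[-r,r]^d\cap\mathbb Z^d$, and let $\Pi_r$ be the conditional expectation under
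$\nu$ given the configuration in $\Lambda_r$. A \emph{block of size} $\ell\ge1$ is a rectangle
$B$ with sides in $[\ell,3\ell]$. Every $\Lambda_r$ with $r\ge\ell$ can be partitioned into such
blocks. We write $n_B=\sum_{x\in B}\eta(x)$ and $\be_B=n_B/|B|$.

Each transition in \eqref{gen} removes a finite configuration $\sigma$ and adds another one
$\sigma'$. We call $(\sigma,\sigma')$ a \emph{move}, and put $\pi_{\sigma\sigma'}=D_ic_i$ for a
jump and $\pi_{\sigma\sigma'}=k_{\alpha\beta}c^\alpha$ for a reaction. With
$G^\sigma=G(\cdot+\sigma)$, the Poisson measure satisfies
\begin{equation}\label{mecke}
\nu[c^{-\sigma}(\eta)_\sigma G]=\nu[G^\sigma],\qquad
\nu[F\cL G]=\sum_{\text{moves}}\pi_{\sigma\sigma'}\,\nu[F^\sigma(G^{\sigma'}-G^\sigma)].
\end{equation}
By (H2), $\sum\pi_{\sigma\sigma'}(G^{\sigma'}-G^\sigma)=0$ if the sum runs over the reactions at
one site. The same holds for the two jumps across an edge. Therefore
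\[
-\nu[G\cL G]=\cE(G):=\frac12\sum_{\text{moves}}\pi_{\sigma\sigma'}\,
\nu[(G^{\sigma'}-G^\sigma)^2].
\]
We denote by $\cE_\Lambda$ the part which comes from moves inside $\Lambda$. If $f$ is a
probability density with respect to $\nu$ and $f_\Lambda$ is its marginal, the \emph{entropy} and
the \emph{dissipation} in $\Lambda$ are
\[
H_\Lambda=\nu[f_\Lambda\log f_\Lambda],\qquad J_\Lambda=\cE_\Lambda(\sqrt{f_\Lambda}).
\]
Both are superadditive in $\Lambda$.

Besides the entropy inequality $\nu[fG]\le\nu[f\log f]+\log\nu[e^G]$ and Pinsker's inequality,
we use three standard facts.
\begin{itemize}
\item[(a)] Let $\Lambda$ be partitioned into blocks of size $\ell$, and let $\cG$ be generated by
the totals $n_B$. For $f\ge0$ depending on $\Lambda$,
\begin{equation}\label{lsi}
\nu\bigl[f\log(f/\nu[f|\cG])\bigr]\le C\ell^2\,\cE_\Lambda(\sqrt f).
\end{equation}
Indeed, given $\cG$, the particles are independent and uniform in their blocks. The logarithmic
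Sobolev constant of the walk on a segment of length $\ell$ is $O(\ell^2)$, and it tensorises
\cite{DSC}.
\item[(b)] Let $V$ be a function of $n$ independent variables which changes by at most $b$ when
one variable is changed. Under a law of relative entropy $H$, the mean of $V$ changes by at most
$b\sqrt{nH/2}$, see \cite{BLM}.
\item[(c)] For independent centred variables and $p\ge2$,
$\|\sum_jX_j\|_{L^p}^2\le Cp\sum_j\|X_j\|_{L^p}^2$ (Marcinkiewicz--Zygmund inequality).
\end{itemize}

For $\phi,\phi':\mathbb T\to\R^I$ we define
\[
Y(\phi)=\sum_x\phi(x)\cdot(\eta(x)-c),\qquad
\langle\phi,\phi'\rangle=\sum_{x,i}c_i\phi_i(x)\phi'_i(x),
\]
and $Y_s(\phi)$ is the value at $\eta_s$. For the scalar product with weights $c_i$, the
complement $\cS^\perp$ is spanned by the vectors $(\alpha-\beta)/c$. With
$D=(D_1,\dots,D_I)$, \eqref{basis} gives
\[
\zeta_a:=De_a-\lambda_ae_a\in\cS^\perp .
\]
Reactions do not change $Y(\psi e_a)$ for scalar $\psi$. Hence
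$\cL Y(\psi e_a)=Y(\Delta\psi\,De_a)$, where $\Delta$ is the lattice Laplacian.

Let $\Phi_\ell$ be the periodisation of $\ell^{-d}\exp(-\sqrt{1+|x|^2/\ell^2})$. Then
$\ell|\nabla\Phi_\ell|+\ell^2|\Delta\Phi_\ell|\le C\Phi_\ell$. The kernel $p_s$ of $e^{s\Delta}$
satisfies, for fixed $\lambda>0$, $j\le3$ and $1\le s\le2T$, the classical bounds
\begin{equation}\label{heat}
|\nabla^jp_{\lambda s}|\le Cs^{-j/2}\Phi_{\sqrt s},\qquad
p_{\lambda s}(0)=(4\pi\lambda s)^{-d/2}(1+O(1/s)).
\end{equation}
Moreover $p_s*\Phi_\ell\le e^{Cs/\ell^2}\Phi_\ell$ for all $s\ge0$. We write $\PP_\nu$ for the
law of the process started from $\nu$.

\begin{Lem}\label{apriori}
There is $C_0>2|c|$ such that the following holds under $\PP$ and under $\PP_\nu$, for
$1\le\ell\le T$ and $k\ge2$.
\begin{itemize}
\item[i)] If $B$ is a block of size $\ell$, then $\sup_{s\le\ell^2}|\be_B(s)|$ has $L^k$ norm at
most $C_k$. If $\ell\ge T^\eps$ for a fixed $\eps>0$, this supremum is at most $C_0$ w.o.p.
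\item[ii)] Let $t\le\ell^2$, and let $\psi_s$ be deterministic and $C^1$ in time, with
$|\psi_s|+\ell|\nabla\psi_s|\le W\Phi_\ell$. Then
\begin{equation}\label{dynkin}
Y_t(\psi_te_a)=\Xi+\int_0^tY_s(\pa_s\psi_s\,e_a+\Delta\psi_s\,De_a)\,ds,
\qquad\|\Xi\|_{L^k}\le C_kW\ell^{-d/2},
\end{equation}
where $\Xi$ is the sum of $Y_0(\psi_0e_a)$ and the Dynkin martingale.
\end{itemize}
\end{Lem}

\begin{proof}[\bf Proof of Lemma \ref{apriori}]
Let $\phi\in\cS$ have positive entries. Put $Z_s=\sum_x\Phi_\ell(x)\,\phi\cdot\eta_s(x)$ and
$Z^*=\sup_{s\le\ell^2}Z_s$. By conservation of mass, $Z^*$ has finite moments. The drift of $Z$
is at most $C\ell^{-2}Z$, so $Z^*\le C(Z_0+M^*)$, where $M^*$ is the supremum of the modulus of
the martingale part. This martingale has jumps of size at most $C\ell^{-d-1}$ and predictable
bracket at most $C\ell^{-d}Z^*$. The Burkholder--Rosenthal inequality gives
\[
\|M^*\|_{L^k}\le C_k\ell^{-d/2}\bigl(1+\|Z^*\|_{L^k}^{1/2}\bigr).
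\]
By (c), $\|Z_0-\EE Z_0\|_{L^k}\le C_k\ell^{-d/2}$. It follows first that
$\|Z^*\|_{L^k}\le C_k$, and then that $\|(Z^*-C)_+\|_{L^k}\le C_k\ell^{-d/2}$ with $C$
independent of $k$. With translation invariance this proves i).

In ii), the martingale has jumps at most $CW\ell^{-d-1}$ and bracket at most
$CW^2\ell^{-d}Z^*$. The initial term is centred by (H2). The same two inequalities conclude
the proof.
\end{proof}

In particular, all moments of $\eta_s(x)$, $s\le T$, are bounded by powers of $T$. Events of
negligible probability therefore contribute negligibly to the expectations of the polynomials
considered below. We use this without further mention.

\section{Entropy estimates for conditioned processes}\label{entropy}

The goal of this section is Proposition \ref{decay}, which describes $\mu_T$ on the diffusive
scale. Lemma \ref{block} is a functional inequality in one block. Lemma \ref{balance} is the
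entropy balance of a conditioned process, and Lemma \ref{eed} bounds its entropy by its
dissipation.

\begin{Lem}\label{block}
Let $B$ be a block of size $\ell$, and let $E$ denote the expectation under a probability
measure $f\nu$ on the configurations in $B$.
\begin{itemize}
\item[i)] If $\phi$ is supported in $B$ and $|\phi|\le C/|B|$, then
\[
E\min\bigl(Y(\phi)^2,|Y(\phi)|\bigr)\le C(H_B+1)/|B|.
\]
\item[ii)] For fixed $\zeta\in\cS^\perp$,
\[
|E\,\zeta\cdot(\be_B-c)|\le C(\ell^2J_B/|B|)^{1/2}+C(H_B+1)/|B|.
\]
\item[iii)] If $\psi$ is a probability weight on $B$ with $\psi\le C/|B|$, then
\[
E\bigl[|\be_B-c|^2;\,|\be_B|\le C_0\bigr]\le C\,\frac{\ell^2J_B+1}{|B|}+C\sum_aE\,Y(\psi e_a)^2.
\]
\end{itemize}
\end{Lem}

\begin{proof}[\bf Proof of Lemma \ref{block}]
Bernstein's inequality gives $\nu(|Y(\phi)|>x)\le2\exp(-|B|\min(x^2,x)/C)$, and i) follows from
the entropy inequality.
\medskip

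\noindent\textbf{Step 1: Replacement by averages.}
Write $\be=\be_B$. Let $\widehat H$ be the relative entropy of the conditional laws given $\be$.
By \eqref{lsi}, $E\widehat H\le C\ell^2J_B$. If $V$ changes by at most $C/|B|$ when one particle
is displaced, then (b) gives
\begin{equation}\label{repl}
\bigl|E[V|\be]-\nu[V|\be]\bigr|^2\le C\widehat H/|B|\qquad\text{on }\{|\be|\le2C_0\}.
\end{equation}
For a reaction $\alpha\to\beta$, this applies to
\[
V=\frac1{|B|}\sum_{x\in B}\Bigl(\frac{\alpha!}{c^\alpha}1_{\{\eta(x)=\alpha\}}
-\frac{\beta!}{c^\beta}1_{\{\eta(x)=\beta\}}\Bigr).
\]
By the Poisson approximation of the binomial law,
$\nu[V|\be]=Q_{\alpha\beta}(\be)+O(1/|B|)$ on the same set, where
\[
Q_{\alpha\beta}(u)=e^{-\sum_iu_i}\bigl((u/c)^\alpha-(u/c)^\beta\bigr).
\]
Let $\chi=\chi(\be)$ be a fixed Lipschitz function supported in $\{|\be|\le2C_0\}$. By
\eqref{mecke},
\[
E[\chi V]=\frac1{|B|}\sum_{x\in B}
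\nu\bigl[1_{\{\eta(x)=0\}}\bigl((f\chi)^{\alpha_x}-(f\chi)^{\beta_x}\bigr)\bigr].
\]
We use the identity $v^2\chi_1-w^2\chi_2=(v-w)(v\chi_1+w\chi_2)+vw(\chi_1-\chi_2)$ with
$v^2=f^{\alpha_x}$ and $w^2=f^{\beta_x}$. We have
$|\chi^{\alpha_x}-\chi^{\beta_x}|\le C/|B|$ and
$\nu[1_{\{\eta(x)=0\}}(f\chi^2)^{\alpha_x}]\le CE\chi^2$, and the same bound holds for $\beta$
and with $\chi$ replaced by $1$. So the Cauchy--Schwarz inequality and \eqref{repl} yield
\begin{equation}\label{test}
\bigl|E[\chi\,Q_{\alpha\beta}(\be)]\bigr|\le C(\ell^2J_B/|B|)^{1/2}(E\chi^2)^{1/2}+C/|B|.
\end{equation}

\noindent\textbf{Step 2: Two choices of $\chi$.}
Let $0\le\chi_0\le1$ be such a function, equal to $1$ for $|u|\le C_0$. Then
\[
\chi_0Q_{\alpha\beta}(u)=e^{-\sum_ic_i}\,\frac{\alpha-\beta}c\cdot(u-c)
+O\bigl(\min(|u-c|^2,|u-c|)\bigr).
\]
Thus \eqref{test} with $\chi=\chi_0$ and i) prove ii).

The choice $\chi=\chi_0Q_{\alpha\beta}$ gives
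$E[\chi_0Q_{\alpha\beta}^2]\le C(\ell^2J_B+1)/|B|$. Next, for $u\ge0$ with $|u|\le C_0$,
\begin{equation}\label{ode}
|u-c|^2\le C\sum_{\alpha\to\beta}Q_{\alpha\beta}(u)^2+C\sum_a\bigl(e_a\cdot(u-c)\bigr)^2.
\end{equation}
Away from $c$ this follows from (H3) and compactness. Near $c$ it suffices to linearise. If all
the linearised terms vanish at $v$, then $v/c\in\cS$ and $e_a\cdot v=0$ for all $a$, so
$\sum_iv_i^2/c_i=0$.

Finally, $\nu[Y(\psi e_a)|\be]=e_a\cdot(\be-c)$. By \eqref{repl}, its square is at most
$2E[Y(\psi e_a)^2|\be]+C\widehat H/|B|$ on $\{|\be|\le C_0\}$. Inserting these bounds into
\eqref{ode} proves iii).
\end{proof}

Fix $A>0$. A \emph{tilt} is a measure on paths of the form
\[
\tP=\tfrac12\PP(\,\cdot\,|\mathcal B)+\tfrac12\PP_\nu,\qquad\PP(\mathcal B)\ge T^{-A}.
\]
We require that on $\mathcal B$ the total number of particles is bounded by some constant, and
that $\Lambda_{T+1}$ contains at most $T^{d+1}$ particles up to time $T$. By Lemma
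\ref{apriori}, for large $T$ every event of probability at least $2T^{-A}$ contains such a
$\mathcal B$. Events which hold w.o.p.\ under $\PP$ and $\PP_\nu$ do so under $\tP$. By
H\"older's inequality, bounds on all moments carry over to $\tP$ up to a factor $T^\eps$.

Let $f_r(s)$, $H_r(s)$, $J_r(s)$ be the density, the entropy and the dissipation in $\Lambda_r$
of the law $f(s)\nu$ of $\eta_s$ under $\tP$. We set
\[
L=\lceil\sqrt T\log^2T\rceil,\quad\omega_r=\frac{e^{-r/L}}{4L},\quad
h=L^{-d}\sum_r\omega_rH_r,\quad\cD=L^{-d}\sum_r\omega_rJ_r,
\]
where the sums run over the integers $L\le r\le T$. Note that $\sum_r\omega_r\le1/4$,
$H_L\le CL^dh$ and $J_L\le CL^d\cD$.

\begin{Lem}\label{balance}
As $T\to\infty$, uniformly over all tilts and $0\le s\le t\le T$,
\[
h(t)+\int_s^t\cD\le(1+o(1))\,h(s)+T^{-d/2}.
\]
\end{Lem}

\begin{proof}[\bf Proof of Lemma \ref{balance}]\hfill\\
\textbf{Step 1: The cost of conditioning.}
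The functions $f_r$ are bounded, Lipschitz in time and at least $1/2$. Put
$U=\sum_r\omega_r\log f_r$. The exponential of
\[
U(t,\eta_t)-U(s,\eta_s)-\int_s^t(\pa_\tau U+e^{-U}\cL e^U)(\tau,\eta_\tau)\,d\tau
\]
has mean at most $1$ under $\PP$ and under $\PP_\nu$. By Jensen's inequality, the expression
itself has $\tP$-mean at most $A\log T$. Since
$\tE\,\pa_\tau U=\sum_r\omega_r\nu[\pa_\tau f_r]=0$, we get
\begin{equation}\label{dv}
L^d(h(t)-h(s))\le A\log T+\int_s^t\sum_{\text{moves}}\pi_{\sigma\sigma'}
\nu\bigl[f^\sigma(e^{U^{\sigma'}-U^\sigma}-1)\bigr]d\tau .
\end{equation}
For a given move, $U^{\sigma'}-U^\sigma$ is a combination of two kinds of terms. Each box
containing the move contributes $\frac12\log(f_r^{\sigma'}/f_r^\sigma)$ with weight
$2\omega_r$. The box whose boundary is crossed, if there is one, contributes
$\frac1L\log(f_r^{\sigma'}/f_r^\sigma)$ with weight $L\omega_r$. The total weight is at most
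$1$. By convexity of the exponential, the integrand in \eqref{dv} is at most
\begin{equation}\label{split}
-2\sum_r\omega_rJ_r+\sum_rL\omega_r\sum_{(i,x,y)}D_ic_i\,\nu[f_r\,\mathsf B(v,z)].
\end{equation}
The inner sum runs over species $i$ and neighbours $x\in\Lambda_r$, $y\notin\Lambda_r$.
Writing $f^x$ for $f^{\mathbf 1_{i,x}}$, we have put
\[
v=\frac{f_r^x}{f_r},\qquad z=\frac{\Pi_r[f^y]}{f_r},\qquad
\mathsf B(v,z)=(v^{1/L}-1)(z-v^{1-1/L}).
\]
By \eqref{mecke}, $c_iz$ is the conditional mean of $\eta_i(y)$ given the configuration in
$\Lambda_r$. So $z\le CT^{d+1}$.
\medskip

\noindent\textbf{Step 2: The boundary terms.}
Let $v'=v^{1-1/L}$. Then $\mathsf B>0$ only if $v'$ lies between $1$ and $z$. In that case,
with $M=\max(v',z)$,
\[
v\le2M,\qquad\sqrt M\,|v^{1/L}-1|\le C\,\frac{\log T}L\,|\sqrt z-1|.
\]
For $1\le v'\le z$ this follows from $\log v\le2\log z$ and
$\sqrt z\log z\le C\log T\,(\sqrt z-1)$. For $z\le v'\le1$ it follows from
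$\sqrt{v'}\log(1/v')\le2(1-\sqrt{v'})$. Since
$|z-v'|\le C\sqrt M|\sqrt z-\sqrt v|+M|v^{1/L}-1|$, Young's inequality gives
\begin{equation}\label{bdry}
\mathsf B(v,z)\le\frac1e(\sqrt z-\sqrt v)^2+\frac C{T\log^2T}(\sqrt z-1)^2.
\end{equation}
By joint convexity,
$\nu[f_r(\sqrt z-\sqrt v)^2]\le\nu[(\sqrt{f^y_{r'}}-\sqrt{f^x_{r'}})^2]$ for all $r'>r$.
A law with mean $c_iz$ has entropy at least $c_i(z\log z-z+1)\ge c_i(\sqrt z-1)^2$ relative to
the Poisson law with mean $c_i$. Each $y$ has only one neighbour in $\Lambda_r$, so the chain
rule for the entropy gives
\[
\sum_{(i,x,y)}c_i\,\nu[f_r(\sqrt z-1)^2]\le H_{r+1}-H_r .
\]
For $r\le T-L$ we have $L\omega_r\le e\sum_{r<r'\le T}\omega_{r'}$. Exchanging the sums over
$r$ and $r'$, we see that these $r$ contribute at most $L^d(\cD+Ch/(T\log^2T))$ to the second
term of \eqref{split}. For $r>T-L$, the weight $\omega_r$ is negligible and
$\mathsf B\le CT^{d+1}$. Since $L^{-d}\log T=o(T^{-d/2})$, Gronwall's lemma concludes the proof.
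\end{proof}

A \emph{bump} of a large block $B$ of size $\ell$ is a probability weight $\psi_B$ which
vanishes outside $B$ and on the boundary sites of $B$, with
$|\nabla^j\psi_B|\le C\ell^{-d-j}$ for $j\le3$. Given $\ell\le L$, we partition each
$\Lambda_r$ into blocks of size $\ell$ and write
\[
\operatorname{Av}X_B=L^{-d}\sum_r\omega_r\sum_{B\subset\Lambda_r}|B|\,X_B .
\]
Then $\operatorname{Av}1\le C$, $\operatorname{Av}(H_B/|B|)\le h$ and
$\operatorname{Av}(J_B/|B|)\le\cD$.

\begin{Lem}\label{eed}
If at time $s$ every block of size $\ell$ satisfies $|\be_B|\le C_0$ w.o.p., then
\[
h(s)\le C\ell^2\,\cD(s)+C\sum_a\operatorname{Av}\tE\,Y_s(\psi_Be_a)^2+C\ell^{-d}\log T
\]
for large $T$, with $C$ independent of $A$ and $\ell$.
\end{Lem}

\begin{proof}[\bf Proof of Lemma \ref{eed}]
By \eqref{lsi}, $H_r$ is at most $C\ell^2J_r$ plus the relative entropy of the totals. The latter
is at most $\sum_B\tE[-\log\nu(n_B)]$, where $\nu(n_B)$ is the $\nu$-probability of the observed
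value. Stirling's formula gives $-\log\nu(n_B)\le C|B||\be_B-c|^2+C\log T$. It remains to apply
Lemma \ref{block} iii).
\end{proof}

We denote the smoothed conserved fields by $X_a^s=Y(p_{\lambda_as}\,e_a)$.

\begin{Pro}\label{decay}
Under the assumptions of Theorem \ref{main}, the following holds for every small $\eps>0$.
\begin{itemize}
\item[i)] If the event $\mathcal A$ depends on $\Lambda_L$ and
$\nu(\mathcal A)\le\exp(-T^\eps)$, then $\mu_T(\mathcal A)$ is negligible.
\item[ii)] For $T^{1-\eps}\le s\le T$, and with $C_d$ depending only on $d$,
\[
(\mu_T-\nu)[X^s_aX^s_b]=\Theta_{ab}(T+s)+O(T^{-d/2-1/8+C_d\eps}).
\]
\end{itemize}
\end{Pro}

\begin{proof}[\bf Proof of Proposition \ref{decay}]
For $0\le\rho\le d/4$, consider the statement
\[
S(\rho):\qquad\text{for every $A$,}\quad h(s)\prec(1+s)^{-2\rho}\quad
\text{uniformly over all tilts and }s\le T.
\]
The entropy $H_r(0)$ is at most the mean of $-\log\nu(\eta_0|_{\Lambda_r})$, hence at most
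$C\sum_{x\in\Lambda_r}\tE(1+|\eta_0(x)|^2)$. So $h(0)\prec1$, and Lemma \ref{balance} gives
$S(0)$.
\medskip

\noindent\textbf{Step 1: $S(\rho)$ holds for some $\rho>0$.}
Let $M\ge2$ be a constant, $T^\eps\le s\le T/2$, $\ell=M\sqrt s$ and $\tau\in[s,2s]$. By Lemma
\ref{apriori}, the blocks of size $\ell$ satisfy $|\be_B|\le C_0$ up to time $2s$, w.o.p. In
particular $Y(\ell^2\Delta\psi_B\,De_a)$ is bounded w.o.p., and Lemma \ref{block} i) controls its
second moment. Thus \eqref{dynkin}, applied to $\psi_B$, gives
\[
\operatorname{Av}\tE\,Y_\tau(\psi_Be_a)^2\le T^\eps s^{-d/2}+\frac C{M^4s}\int_0^{2s}h .
\]
We insert this into Lemma \ref{eed} and average over $\tau$. By Lemma \ref{balance},
\[
h(2s)\le2h(\tau)+T^{-d/2},\qquad\int_s^{2s}\cD\le(1+o(1))h(s)-h(2s)+T^{-d/2}.
\]
We obtain, for large $T$ and with $C_1$ independent of $M$, $A$ and $\eps$,
\[
(1+C_1M^2)\,h(2s)\le\Bigl(\frac14+C_1M^2\Bigr)h(s)+\frac{C_1}{M^4s}\int_0^{2s}h
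+C_MT^\eps s^{-d/2}.
\]
Fix $M$ with $M^4\ge16C_1$. Then fix $\rho\in(0,1/4]$ such that
$\vartheta:=4^\rho(\frac12+C_1M^2)/(1+C_1M^2)<1$. Let $h^*=\sup_{s\le T}s^{2\rho}h(s)$. We have
$s^{-1}\int_0^{2s}h\le4h^*s^{-2\rho}$. Using $S(0)$ for times below $2T^\eps$, we find
$h^*\le\vartheta h^*+CT^{2\eps}$. This proves $S(\rho)$.
\medskip

\noindent\textbf{Step 2: Rare events.}
Assume $S(\rho)$. For events $\mathcal A$ depending on $\Lambda_L$, we claim that
\begin{equation}\label{rare}
\nu(\mathcal A)\le\exp(-T^{d/2-2\rho+\eps})\quad\Longrightarrow\quad
\mu_T(\mathcal A)\text{ is negligible}.
\end{equation}
Otherwise there are, for some $A$ and arbitrarily large $T$, tilts with
$\mathcal B\subset\{\eta_T\in\mathcal A\}$. For them
$H_L(T)\ge\frac12\log(1/\nu(\mathcal A))-\log2$, which contradicts
$H_L(T)\prec T^{d/2-2\rho}$.
\medskip

\noindent\textbf{Step 3: The non-conserved modes.}
Assume $S(\rho)$ with $\rho>0$, and put $\rho'=\rho+\min(\rho,1/8)$. Let $\psi_s$ be
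deterministic, with
\begin{equation}\label{smooth}
|\nabla^j\psi_s|\le WT^{-j/2}\Phi_{\sqrt T},\qquad j\le3,\quad s\le T.
\end{equation}
We claim the following Boltzmann--Gibbs principle under $\PP$:
\begin{equation}\label{bg}
\mathcal R:=\int_0^TY_s(\Delta\psi_s\,\zeta_a)\,ds\prec WT^{-\rho'}.
\end{equation}
If the $D_i$ are equal, then $\zeta_a=0$. So let $d\le3$ and $W=1$.

The stationary half of a tilt does not contribute to $\tE\mathcal R$, and we may condition on
either of the events $\{\pm\mathcal R>T^{\eps-\rho'}\}$. Hence it suffices to show
$\tE\mathcal R\prec T^{-\rho'}$ for all tilts.

The sites outside $\Lambda_L$ contribute negligibly. At time $s$ we partition $\Lambda_L$ into
blocks of size $\ell=(1+s)^{3/8}$. On each block, $T\Delta\psi_s$ is the sum of a constant
$O(T^{-d/2})$ and a remainder $O(T^{-d/2-1/8})$. For the constant we use Lemma \ref{block} ii).
For the remainder we use $|\tE\eta_s(x)-c|\le C(H_{\{x\}}^{1/2}+H_{\{x\}})$ and
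$\sum_{x\in\Lambda_L}H_{\{x\}}\le H_L$. This gives
\[
\tE\mathcal R\prec\frac1T\int_0^T\Bigl((1+s)^{3/8}\sqrt{\cD}+h+(1+s)^{-3d/8}
+T^{-1/8}\sqrt h\Bigr)ds .
\]
By Lemma \ref{balance}, $\int_0^1\sqrt\cD\prec1$ and
$\int_s^{2s}\sqrt\cD\prec s^{1/2-\rho}$. As $\rho\le3/4$, the four terms are, in the sense of
$\prec$, at most
\[
T^{-\rho-1/8},\qquad T^{-\min(2\rho,1)},\qquad T^{-\min(3d/8,1)},\qquad T^{-\rho-1/8}.
\]
For $d\le3$ we have $\rho'\le d/4+1/8\le\min(3d/8,1)$. This proves \eqref{bg}.
\medskip

\noindent\textbf{Step 4: $S(d/4)$ holds.}
Assume $S(\rho)$ with $\rho>0$, and put $\rho''=\min(\rho',d/4)$. Let $\eps<\rho/d$, and let
$B\ni0$ be a block of size $T^{1/2-\eps}$. By \eqref{rare}, $|\be_B(T)|\le C_0$ w.o.p. The
function $\psi_s=p_{\lambda_a(T-s)}*\psi_B$ satisfies \eqref{smooth} with
$W=CT^{(d+3)\eps}$. For this function the integral in \eqref{dynkin} is $\mathcal R$. Hence
\[
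Y_T(\psi_Be_a)\prec T^{(d+3)\eps-\rho''}.
\]
These two bounds are translation invariant statements about $\mu_T$, and they also hold for
$\nu$. We apply them with $T$ replaced by $\tau\in[T^\eps,T]$. The exceptional probabilities are
still negligible in $T$. Lemma \ref{eed} gives
\[
h(\tau)\le C\tau^{1-2\eps}\,\cD(\tau)+T^{C\eps}\tau^{-2\rho''}.
\]
Averaging over $\tau\in[s,2s]$ and using Lemma \ref{balance}, we find
\[
h(2s)\le Cs^{-2\eps}h(s)+CT^{C\eps}s^{-2\rho''},\qquad T^\eps\le s\le T/2.
\]
We iterate this $\lceil d/\eps\rceil$ times and use $S(0)$, which also covers the times
$O(T^\eps)$. As $\eps$ is arbitrarily small, $S(\rho'')$ follows. Starting from Step 1, finitely
many repetitions give $S(d/4)$. Now i) is \eqref{rare}.
\medskip

\noindent\textbf{Step 5: The covariance.}
By i) and Bernstein's inequality, $\be_{\Lambda_L}(T)-c\prec T^{-d/4}$. Hence
$u(T)-c\prec T^{-d/4}$. Since $T$ is arbitrary, $\int_0^T|u(\tau)-c|\,d\tau\prec T^{3/4}$.

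Put $t=T+s$ and $\psi_\tau=p_{\lambda_a(t-\tau)}$. By \eqref{heat}, condition \eqref{smooth}
holds with $W=CT^{(d+3)\eps}$. By \eqref{dynkin} and \eqref{bg},
\[
X_a^s(\eta_T)=\Xi_a+\mathcal R_a,\qquad\|\Xi_a\|_{L^2}\le CWT^{-d/4},\qquad
\|\mathcal R_a\|_{L^2}\prec WT^{-d/4-1/8}.
\]
With $\lambda=\lambda_a+\lambda_b$, the initial terms and the bracket of the martingales give
\[
\EE\,\Xi_a\Xi_b=(\Gamma_{ab}+\delta_{ab})\,p_{\lambda t}(0)
-2\int_0^T\sum_iD_iu_i(\tau)\,e_{a,i}e_{b,i}\,\Delta p_{\lambda(t-\tau)}(0)\,d\tau .
\]
Replacing $u(\tau)$ by $c$ causes an error $\prec s^{-d/2-1}T^{3/4}$. By \eqref{basis}, the
second term then equals $\delta_{ab}(p_{\lambda s}(0)-p_{\lambda t}(0))$. Since
$\nu[X_a^sX_b^s]=\delta_{ab}\,p_{\lambda s}(0)$, assertion ii) follows from \eqref{heat} and
\eqref{Theta}.
\end{proof}

\section{Estimates on small scales and the rate of convergence}\label{conv}

In this section the large parameter is called $t$. We call
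$w_\tau=\mu_\tau-\nu-q_\Theta$, $\tau\in[t/2,t]$, \emph{admissible} if $\Theta$ does not depend
on $\tau$ and is bounded by a fixed power of $t$. We write $\|w\|_r$ for the total variation norm
of the marginal on $\Lambda_r$. The density of $q_\Theta$ on $\Lambda_r$ is a quadratic
polynomial in the totals, and its $L^2(\nu)$ norm is at most $C|\Theta|r^d$ for $r\ge1$.
An admissible $w$ has three properties.
\begin{itemize}
\item[(W1)] It solves $\frac d{d\tau}w_\tau[G]=w_\tau[\cL G]$.
\item[(W2)] We have $w_\tau[1]=0$, and $w_\tau[Y(\phi)]=0$ if $\phi$ takes values in $\cS$. This
follows from the conservation laws, translation invariance and the definition of $c(y)$.
\item[(W3)] Let $G$ depend on $\Lambda_{\sqrt t}$ and be bounded by a fixed polynomial in $t$ and
in the number of particles there. If $\nu(G\ne0)\le\exp(-t^\eps)$, then $w_\tau[G]$ is
negligible. This follows from Proposition \ref{decay} i).
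\end{itemize}

The first Lemma replaces the dynamics by that of a closed box. Let $\cL'$ be the generator
\eqref{gen} on $\Lambda_R$ with periodic boundary conditions, and let $P'_s=e^{s\cL'}$.

\begin{Lem}\label{closure}
Let $\eps>0$, $t^\eps\le R\le\sqrt t/2$, $0\le s\le R^2t^{-2\eps}$ and $t/2\le t_0\le t-s$. If
$w$ is admissible and $|g|\le1$ depends on $\Lambda_{R/2}$, then
$w_{t_0+s}[g]-w_{t_0}[P'_sg]$ is negligible.
\end{Lem}

\begin{proof}[\bf Proof of Lemma \ref{closure}]
We may take $R$ to be an integer. Put $G=P'_\tau g$ and $V_r=\nu[(G-\Pi_rG)^2]$ for
$-1\le r\le R$, where $\Pi_{-1}=\nu$. Let $j_r$ be the part of the Dirichlet form of $G$ which
comes from the edges leaving $\Lambda_r$, and $j_{-1}=0$. We claim that
\begin{equation}\label{cut}
\tfrac12\dot V_r\le-\sum_{r<r'<R}j_{r'}+C\sqrt{j_r\,(V_r-V_{r+1})},\qquad-1\le r<R.
\end{equation}
Indeed, $\frac12\dot V_r=\nu[(G-\Pi_rG)\cL'G]$. The moves inside $\Lambda_r$ commute with
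$\Pi_r$ and give a non-positive contribution. The moves outside give minus their Dirichlet form.
For a boundary edge $(i,x,y)$, put $G_0=\Pi_rG$, $G_1=\Pi_r[G^x]$ and $G_2=\Pi_r[G^y]$. It
contributes $D_ic_i$ times
\[
-\nu[(G^x-G^y)^2]+\nu[(G_1-G_2)^2]+\nu[(G_1-G_2)(G_2-G_0)].
\]
The sum of the first two terms is non-positive. By \eqref{mecke},
$G_2-G_0=\Pi_r[G\,(\eta_i(y)-c_i)]/c_i$. So Bessel's inequality gives
$\sum_{(i,x,y)}c_i\,\nu[(G_2-G_0)^2]\le V_r-V_{r+1}$, and \eqref{cut} follows.

Let $\ell=Rt^{-\eps}$ and $\mathcal V=\sum_{r=-1}^{R-1}e^{r/\ell}(V_r-V_{r+1})$. Summation by
parts, \eqref{cut} and Young's inequality give $\dot{\mathcal V}\le C\ell^{-2}\mathcal V$. Since
$\mathcal V(0)\le e^{R/(2\ell)}$, we get $V_{R-1}\le C\exp(-t^\eps/2)$ for $\tau\le s$.

The operator $\cL-\cL'$ contains only jumps, and it annihilates $\Pi_{R-1}G$. Therefore
$\nu|(\cL-\cL')G|\le CR^d\sqrt{V_{R-1}}$. By Markov's inequality, $(\cL-\cL')G$ is negligible
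outside a set of $\nu$-measure $\exp(-t^{\eps/2})$. It is also bounded by a constant times the
number of particles in $\Lambda_{R+1}$. By (W1) and (W3), the derivative of
$\tau\mapsto w_{t_0+s-\tau}[P'_\tau g]$ is negligible.
\end{proof}

The next Proposition is one step of the iteration. Let $\kappa>0$ and
\[
\theta=t^{-9\kappa},\qquad\delta=\frac1{8d},\qquad
\mathcal T(R)=\bigl[\tfrac12\theta^{2\delta}R^2,\ \theta^{2\delta}R^2\bigr].
\]

\begin{Pro}\label{step}
There is $K_0=K_0(d)$ such that the following holds for all fixed $\kappa,A>0$. Let
$R\le\sqrt t/2$, $r=\theta^{1+\delta}R\ge\theta^{-K_0}$ and $s\in\mathcal T(R)$. Let $w$ be
admissible with $\|w_{t-s}\|_R\le R^d\mathsf e$, where $t^{-A}\le\mathsf e\le t^A$. Put
$\Theta'_{ab}=w_{t-s}[X_a^sX_b^s]$. Then there is $s'\in\mathcal T(r)$ such that
\[
\Theta'\prec\theta^{-1/8}\mathsf e,\qquad
\|w_{t-s'}-q_{\Theta'}\|_r\prec\theta^{1/4}\,r^d\,\mathsf e .
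\]
\end{Pro}

\begin{proof}[\bf Proof of Proposition \ref{step}]
Let $K=t^\eps$ with $\eps$ arbitrarily small. We write $\lesssim$ for an inequality up to a
factor $K^C$, with $C$ independent of $\eps$. In powers $\theta^{\pm C}$, the exponent depends
only on $d$, and not on $K_0$. We choose $K_0$ so large that, for the finitely many such powers
below,
\begin{equation}\label{small}
\theta^{-C}r^{-1/4}\le\theta^{d+1}.
\end{equation}
By H\"older's inequality,
\begin{equation}\label{holder}
\nu|FG|\le C\,(\nu|F|+e^{-K})\,\|G\|_{L^K(\nu)}\qquad\text{if }|F|\le4e^K .
\end{equation}
Let $V$ be a fixed polynomial with $\nu[V(\eta(0))]=0$. By (c), the sum
$\sum_x\psi(x)V(\eta(x))$ has $L^{CK}(\nu)$ norm $\lesssim\|\psi\|_{\ell^2}$. All moment bounds
below follow from (c) in this way.
\medskip

\noindent\textbf{Step 1: Reduction to a bounded density in a closed box.}
Let $F$ be the density of $w_{t-s}/(R^d\mathsf e)$ on $\Lambda_R$. Then
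$\nu(|F|>e^K)\le e^{-K}$. By (W3), we may set $F=0$ on this set, at a negligible cost against
test functions of polynomial growth. Since $R\ge\theta^{-\delta}\sqrt s$, we may also replace
$p$ in $X^s_a$ by the heat kernel of the periodic box $\Lambda_R$. From now on $p$ denotes this
kernel. By \eqref{holder},
\[
|\Theta'|\lesssim s^{-d/2}R^d\mathsf e\lesssim\theta^{-1/8}\mathsf e .
\]
Hence $\|w_{t-s}-q_{\Theta'}\|_R\lesssim\theta^{-1/8}R^d\mathsf e$. Moreover,
\[
\nu_y[X_a^sX_b^s]=y_ay_b+p_{(\lambda_a+\lambda_b)s}(0)\sum_ic_i(y)e_{a,i}e_{b,i},
\]
so that $q_{\Theta'}[X^s_aX^s_b]=\Theta'_{ab}+O(s^{-d/2}|\Theta'|)$. We replace $w$ by
$w-q_{\Theta'}$ and divide by $K^C\theta^{-1/8}R^d\mathsf e$. This does not affect (W1)--(W3) or
Lemma \ref{closure}. As $(r/R)^d=\theta^{d+1/8}$, it remains to prove that
\begin{equation}\label{hyp}
\|w_{t-s}\|_R\le1,\qquad|w_{t-s}[X_a^sX_b^s]|\le\theta s^{-d/2}
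\end{equation}
imply $\|w_{t-s'}\|_r\lesssim\theta^{d+1/2}$.

Let $F_0$ be the density of the new $w_{t-s}$ on $\Lambda_R$, truncated as above. Evolve its
positive and negative parts by the periodic dynamics. The resulting densities satisfy
$0\le F^\pm_\tau\le e^K$ and $\nu[F^\pm_\tau]\le1$. Put $F_\tau=F_\tau^+-F_\tau^-$ and
$\cI(\tau)=\sum_\pm\cE(\sqrt{F^\pm_\tau})$, with the Dirichlet form of the periodic box.
Since $\frac d{d\tau}\nu[F^\pm\log F^\pm]\le-2\cE(\sqrt{F^\pm})$, we have
$\int_0^s\cI\lesssim1$. So we can choose $s'\in\mathcal T(r)$ such that $\tau_*=s-s'$ satisfies
\begin{equation}\label{good}
\cI(\tau_*)\lesssim(\theta r)^{-2}.
\end{equation}
By Lemma \ref{closure}, it suffices to show
\begin{equation}\label{goal}
|\nu[F_{\tau_*}g]|\lesssim\theta^{d+1/2}\qquad\text{for all }|g|\le1\text{ depending on }\Lambda_r .
\end{equation}

We record two consequences of the dissipation. By \eqref{mecke} and \eqref{holder},
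$\nu[(F^\pm_\tau)^\sigma]+\nu[(F^\pm_\tau)^{\sigma'}]\lesssim1$ for every move. The
Cauchy--Schwarz inequality then gives
\begin{equation}\label{grad}
\sum_{\text{moves}}\bigl(\nu|F_\tau^{\sigma'}-F_\tau^\sigma|\bigr)^2\lesssim\cI(\tau).
\end{equation}
Next, let $\cG$ be generated by the totals of a partition of $\Lambda_{r'}$, $r'\le R$, into
blocks of size $\ell$. Then \eqref{lsi} and Pinsker's inequality, applied to $F^\pm_\tau$, give
\begin{equation}\label{pinsker}
\nu\bigl|\Pi_{r'}F_\tau-\nu[F_\tau|\cG]\bigr|\le C\ell\sqrt{\cI(\tau)}.
\end{equation}

\noindent\textbf{Step 2: Gaussian integration by parts in the non-conserved modes.}
Partition $\Lambda_R$ into blocks of size $\sqrt r$, and let $\overline\phi$ be the blockwise
average of $\phi$. We call $\phi:\Lambda_R\to\R^I$ \emph{regular} if
\[
\|\phi\|_{\ell^2}\le\theta^{-C},\qquad
\|\phi\|_{\ell^\infty}+\|\phi-\overline\phi\|_{\ell^2}\le\theta^{-C}r^{-1/4}.
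\]
Let $\phi_0,\dots,\phi_k$ be regular, with $k\le\theta^{-C}$, and let $\phi_0$ take values in
$\cS^\perp$. Let $G:\R^k\to\R$ and its derivatives of order at most two be bounded by
$\theta^{-C}$. We evaluate $G$ at $(Y(\phi_1),\dots,Y(\phi_k))$ and claim that
\begin{equation}\label{stein}
\Bigl|\nu\Bigl[F_\tau\Bigl(Y(\phi_0)\,G-\sum_{j=1}^k\langle\phi_0,\phi_j\rangle\,\pa_jG\Bigr)\Bigr]\Bigr|
\lesssim\theta^{-C}\bigl(\sqrt{r\,\cI(\tau)}+r^{-1/4}\bigr).
\end{equation}
By \eqref{holder}, we may replace each $\phi_j$ by $\overline{\phi_j}$. Then $G$ is measurable
with respect to the $\sigma$-field $\cG$ of the block totals. By linearity we may assume
$\phi_0=\psi\,(\alpha-\beta)/c$ for a reaction $\alpha\to\beta$ and a blockwise constant $\psi$.
With $W_{\alpha,x}=(\eta(x))_\alpha/c^\alpha$, formula \eqref{mecke} gives
\begin{multline*}
\sum_x\psi(x)\,\nu[(F_\tau^{\alpha_x}-F_\tau^{\beta_x})G]\\
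=\nu\Bigl[F_\tau\sum_x\psi(x)\bigl(W_{\alpha,x}\,G(\eta-\alpha_x)-W_{\beta,x}\,G(\eta-\beta_x)\bigr)\Bigr].
\end{multline*}
By \eqref{grad}, the left-hand side is $\lesssim\theta^{-C}\sqrt\cI$ in modulus. On the right we
expand
\[
G(\eta-\alpha_x)=G-\sum_j\alpha\cdot\phi_j(x)\,\pa_jG+O\Bigl(\theta^{-C}\sum_j|\phi_j(x)|^2\Bigr).
\]
The remainders contribute $\lesssim\theta^{-C}\|\psi\|_{\ell^\infty}$. In the first order terms
we replace $W_{\alpha,x}$ and $W_{\beta,x}$ by their mean $1$, at a cost
$\lesssim\theta^{-C}\max_j\|\psi\phi_j\|_{\ell^2}$. These terms become
$-\sum_j\langle\phi_0,\phi_j\rangle\pa_jG$.

The term of order zero is $GV$ with $V=\sum_x\psi(x)(W_{\alpha,x}-W_{\beta,x})$, and
$\|V\|_{L^K}\lesssim\theta^{-C}$. By \eqref{pinsker} and \eqref{holder}, replacing $V$ by
$\nu[V|\cG]$ costs $\lesssim\theta^{-C}\sqrt{r\cI}$. Finally,
\[
\nu[V|\cG]=\sum_B\psi|_B\,|B|\Bigl(\frac{(n_B)_\alpha}{(c|B|)^\alpha}
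-\frac{(n_B)_\beta}{(c|B|)^\beta}\Bigr)=Y(\phi_0)+\sum_B\psi|_B\,\xi_B .
\]
The $\xi_B$ are independent and centred, and
$|\xi_B|\le C(1+|B||\be_B-c|^2)(1+|\be_B|)^C$. By (c), the last sum has $L^K$ norm
$\lesssim\theta^{-C}r^{-d/4}$. This proves \eqref{stein}.
\medskip

\noindent\textbf{Step 3: Reduction to a smooth function of conserved fields.}
In this step $F=F_{\tau_*}$. Partition $\Lambda_r$ into blocks of size $\ell=\theta^{d+2}r$. By
\eqref{pinsker} and \eqref{good}, at a cost $\lesssim\theta^{d+1}$ we may assume that $g$ is a
function of the vector $n=(n_{B,i})\in\mathbb Z^k$ of totals. Here $k\le\theta^{-C}$.

We show that small shifts of $n$ have little effect. Fix $(B,i)$, and let $n^+$ be $n$ with
$n_{B,i}$ increased by one. Let $v=(\lceil3r\rceil,0,\dots,0)$, so that
$B+v\subset\Lambda_R\setminus\Lambda_r$. For every $\tilde g:\mathbb Z^k\to[-1,1]$, formula
\eqref{mecke} gives
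\[
\frac1{|B|}\sum_{x\in B}\nu[(F^{x+v}-F^x)\,\tilde g(n^+)]
=\nu\Bigl[F\Bigl(\frac{\be_{B+v,i}}{c_i}\,\tilde g(n^+)-\frac{\be_{B,i}}{c_i}\,\tilde g(n)\Bigr)\Bigr].
\]
On the left we telescope along straight paths. They use at most $Cr|B|/\ell$ edges, each at most
$3\ell$ times. By \eqref{grad}, this side is $\lesssim|B|^{-1/2}\sqrt{r\ell\,\cI}$. On the right,
the two fractions differ from $1$ by $\lesssim|B|^{-1/2}$ in $L^K$. With \eqref{good} we get
\begin{equation}\label{shift}
\bigl|\nu[F(\tilde g(n^+)-\tilde g(n))]\bigr|\lesssim\theta^{-1}|B|^{-1/2}.
\end{equation}
Introduce the coordinates $y_{B,i}=(n_{B,i}-c_i|B|)/\sqrt{c_i|B|}$. Extend $g$ to $\R^k$ by
rounding $n$ to the nearest lattice point. Let $G$ be the convolution of this extension, in the
variable $y$, with the centred Gaussian of standard deviation $\theta^{d+2}/k$ in each
coordinate. Then $G(y)$ is an average of $g$ over integer shifts of $n$. The mean length of the
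shift in the coordinate $(B,i)$ is at most $C|B|^{1/2}\theta^{d+2}/k$. By \eqref{shift},
replacing $g$ by $G$ costs $\lesssim\theta^{d+1}$. We have $|G|\le1$, and the derivatives of $G$
of order at most three are bounded by $\theta^{-C}$.

After a rotation in each block, the coordinates are $y_j=Y(\phi_j)$ with orthonormal $\phi_j$.
Each $\phi_j$ is either $|B|^{-1/2}1_B\,e_a$, or $|B|^{-1/2}1_B\,\zeta$ with
$\zeta\in\cS^\perp$. These functions are regular, because
$\|\phi_j-\overline{\phi_j}\|_{\ell^2}^2\le C\sqrt r/\ell$. Let $O_\tau$ be the
Ornstein--Uhlenbeck semigroup in the coordinates of the second kind. Summing over those,
\[
G-O_\infty G=\int_0^\infty\sum_j(y_j-\pa_j)\,\pa_jO_\tau G\,d\tau,\qquad
\pa_jO_\tau G=e^{-\tau}O_\tau\pa_jG .
\]
By \eqref{stein}, \eqref{good} and \eqref{small}, replacing $G$ by $O_\infty G$ costs
$\lesssim\theta^{d+1}$. So we may assume that $G$ depends only on the conserved coordinates,
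and from now on all $\phi_j$ have the form $|B|^{-1/2}1_B\,e_a$.
\medskip

\noindent\textbf{Step 4: Transport back to the initial time.}
Put $\phi_j^\tau=p_{\lambda_a(\tau+\tau_0)}*\phi_j=\psi_j^\tau e_a$, where $a=a(j)$. We have
$\|\phi_j^0-\phi_j\|_{\ell^2}\le C(\tau_0/\ell^2)^{1/4}$. We take $\tau_0=\theta^C\ell^2$ so
small that replacing $\phi_j$ by $\phi^0_j$ in $G$ costs $\lesssim\theta^{d+1}$, and that the
Gram matrix $\Sigma_\tau=(\langle\phi_j^\tau,\phi_l^\tau\rangle)_{j,l}$ satisfies
$\Sigma_0\ge\frac34$. For $\tau\le s$ and $n\le3$,
\begin{equation}\label{reg}
\|\nabla^n\phi_j^\tau\|_{\ell^2}\le\theta^{-C}r^{-n},\qquad
\|\nabla^n\phi_j^\tau\|_{\ell^\infty}\le\theta^{-C}r^{-n-d/2}.
\end{equation}
By \eqref{basis},
\begin{equation}\label{gram}
-(\dot\Sigma_\tau)_{jl}=\sum_{i,x}\sum_{x'\sim x}D_ic_i\,
(\phi^\tau_{j,i}(x')-\phi^\tau_{j,i}(x))(\phi^\tau_{l,i}(x')-\phi^\tau_{l,i}(x)).
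\end{equation}
In particular $\Sigma_\tau$ decreases. Let $G_\tau$ be the convolution of $G$ with the centred
Gaussian of covariance $\Sigma_0-\Sigma_\tau$, and put $U_\tau=G_\tau((Y(\phi_j^\tau))_j)$.

Reactions do not change $U_\tau$. We expand the jumps in $\cL'U_\tau$ to second order. The
coefficient of $\frac12\pa_j\pa_lG_\tau$ is the right-hand side of \eqref{gram} with
$\eta_i(x)$ in place of $c_i$. Therefore
\[
(\cL'-\pa_\tau)U_\tau=\sum_jY(\Delta\psi_j^\tau\,\zeta_{a(j)})\,\pa_jG_\tau+\mathrm{Err}.
\]
The error consists of the second order terms with $\eta_i(x)-c_i$ and of the third order
remainders. By \eqref{reg}, $\|\mathrm{Err}\|_{L^K}\lesssim\theta^{-C}r^{-2-d/2}$.

The functions $\phi_l^\tau$ and $r^2\Delta\psi^\tau_j\,\zeta_{a(j)}$ are regular, and the latter
are orthogonal to the former. We apply \eqref{stein} and integrate over $[0,\tau_*]$. Since
$s\le r^2/\theta^2$ and $\int_0^s\sqrt\cI\lesssim\sqrt s$, this gives
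\[
\bigl|\nu[F_{\tau_*}U_0]-\nu[F_0U_{\tau_*}]\bigr|
\lesssim\theta^{-C}r^{-2}\int_0^s\bigl(\sqrt{r\cI}+r^{-1/4}\bigr)d\tau
\lesssim\theta^{-C}r^{-1/4}\le\theta^{d+1}.
\]

\noindent\textbf{Step 5: Taylor expansion.}
We have $\theta\le r/\sqrt s\le\sqrt2\,\theta$ and $\tau_*+\tau_0=s(1+O(\theta^2))$. The heat
kernel bounds give
\[
\|\phi_j^{\tau_*}\|_{\ell^2}\le C|B|^{1/2}s^{-d/4},\qquad
\bigl\|\phi_j^{\tau_*}-|B|^{1/2}p_{\lambda_as}\,e_a\bigr\|_{\ell^2}\le C\theta|B|^{1/2}s^{-d/4}.
\]
Hence $\operatorname{tr}\Sigma_{\tau_*}\le C\theta^d$ and
$\Sigma_0-\Sigma_{\tau_*}\ge\frac12$. As $|G|\le1$, the first three derivatives of $G_{\tau_*}$,
viewed as multilinear forms on Euclidean space, are bounded by a constant which does not depend
on the number of variables.

Put $y_j=Y(\phi_j^{\tau_*})$ and $\tilde y_j=|B|^{1/2}X_a^s$. In $L^{3K}(\nu)$, the Euclidean
norms satisfy $|y|\lesssim\theta^{d/2}$ and $|y-\tilde y|\lesssim\theta^{d/2+1}$. Thus
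\[
U_{\tau_*}=G_{\tau_*}(0)+\nabla G_{\tau_*}(0)\cdot y
+\tfrac12\nabla^2G_{\tau_*}(0)(\tilde y,\tilde y)+\mathrm{Err}',
\]
with $\|\mathrm{Err}'\|_{L^K}\lesssim\theta^{d+1}+\theta^{3d/2}$. We integrate against $F_0$. By
(W2), the first two terms contribute negligibly. The third is a linear combination of the
products $X_a^sX_b^s$ with coefficients $O(r^d)$. By \eqref{hyp}, it contributes
$O(\theta^{d+1})$. Since $3d/2\ge d+1/2$, estimate \eqref{goal} follows from \eqref{holder}.
\end{proof}

It remains to iterate Proposition \ref{step} from the diffusive scale downwards.

\begin{proof}[\bf Proof of Theorem \ref{main}]
Put $R_n=\theta^{(1+\delta)n}\sqrt t/2$, and let $n_*$ be the largest $n$ with
$R_n\ge\theta^{-K_0}$. For fixed $\kappa$, this number is bounded as $t\to\infty$, and it is
large if $\kappa$ is small. We fix $\kappa=\kappa(d)$ so small that, for large $t$,
\[
n_*/4\ge d(K_0+2)+1,\qquad(9C_d+1)\kappa\le1/8 .
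\]
Let $\Theta^0=0$ and $s_0=\theta^{2\delta}R_0^2$. Trivially $\|\mu_{t-s_0}-\nu\|_{R_0}\le2$. By
induction, Proposition \ref{step} provides times $s_n\in\mathcal T(R_n)$ and matrices
$\Theta^n$, $1\le n\le n_*$, with
\[
\|\mu_{t-s_n}-\nu-q_{\Theta^n}\|_{R_n}\prec\theta^{n/4}R_n^d\,t^{-d/2},\qquad
\Theta^{n}-\Theta^{n-1}\prec\theta^{(n-1)/4-1/8}\,t^{-d/2}.
\]
Hence $\Theta^{n_*}-\Theta^1\prec\theta^{1/8}t^{-d/2}$. The first matrix is
$\Theta^1_{ab}=(\mu_{t-s_0}-\nu)[X_a^{s_0}X_b^{s_0}]$. We evaluate it by Proposition
\ref{decay} ii), with $T=t-s_0$ and $\eps=9\kappa$. This yields
\begin{equation}\label{final}
\Theta^{n_*}=\Theta(t)+O(t^{-d/2-\kappa}).
\end{equation}
We have $R_{n_*}\le\theta^{-K_0-2}$, and $P'_s$ contracts the supremum norm. So Lemma
\ref{closure} carries the last bound from time $t-s_{n_*}$ to time $t$:
\[
\|\mu_t-\nu-q_{\Theta^{n_*}}\|_{R_{n_*}/2}\prec\theta\,t^{-d/2}.
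\]
For large $t$, the function $g$ depends only on $\Lambda_{R_{n_*}/2}$. By (W3), its part on
$\{|g|>t^{\kappa}\}$ contributes negligibly. Together with \eqref{final}, this proves the
Theorem.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{single}]
The vector $\gamma$ has entries of both signs, which gives (H1). The set
$(u^0+\R\gamma)\cap[0,\infty)^I$ is a segment. In its interior $\gamma\cdot\log u$ increases
strictly from $-\infty$ to $+\infty$. At each endpoint exactly one of $u^\alpha$, $u^\beta$
vanishes. This gives (H2) and (H3).

Put $G_{ab}=\sum_i\gamma_ie_{a,i}e_{b,i}$ and write $u^0-c=\xi\gamma$. For Poisson data,
\eqref{basis} and \eqref{Theta} give $\Gamma_{ab}=\xi G_{ab}$. For $\phi\in\cS$ the function
$\phi\cdot c(y)$ is affine, so $\pa_a\pa_bc(0)$ is a multiple of $\gamma$. Differentiating the
constant function $\gamma\cdot\log c(y)$ twice, we find
\[
\pa_a\pa_bc(0)=\frac{G_{ab}}{\sum_i\gamma_i^2/c_i}\,\gamma .
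\]
Theorem \ref{main} with $g=\eta_i(0)$ now gives the expansion of $u(t)$.

Finally, $\mathsf A=0$ if and only if the form $\sum_i\gamma_i\phi_i^2$ vanishes on the
hyperplane $\cS$. Its rank is then at most two. So $\gamma$ has exactly two non-zero entries
$\gamma_i,\gamma_j$, and the condition becomes $\gamma_i\gamma_j(\gamma_i+\gamma_j)=0$.
\end{proof}

\end{document}
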